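\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[DIV15]{typearea}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Imag}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The exact rate of operator growth in the Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the high frequency tail of the infinite temperature spectral measure of every non-scalar local observable of the spin $1/2$ Heisenberg chain. When the Hamiltonian is the sum of nearest neighbor transpositions, the mass above frequency $w$ is $\exp\{-(3/(2\pi^2)+o(1))w^2\}$, whatever the observable. For a single spin we also show that the Lanczos coefficients satisfy $b_n\sim\pi\sqrt{n/3}$ along a set of density one. This establishes, with its constant, the square root law which has been observed numerically in this model. The spectral measure is realized through a random analytic function whose moments are traces of products of $R$-matrices. Crossing symmetry bounds these moments from above, and a stochastic vertex model supplies the matching lower bound.
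\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Operator growth is the study of how a local observable of a many-body quantum system becomes complicated under time evolution. It is commonly measured through the spectral measure $\nu$ of the autocorrelation function of the observable, in two ways:
\begin{enumerate}
\item By the tail of $\nu$, or equivalently the growth of the autocorrelation in imaginary time.
\item By the Lanczos coefficients $b_n$, which are the recurrence coefficients of the polynomials orthogonal with respect to $\nu$.
\end{enumerate}

For interacting spin chains, two kinds of behavior are expected \cite{Parker}:
\begin{enumerate}
\item In a non-integrable chain, $b_n$ should be of order $n/\log n$, the most that locality allows.
\item In standard integrable examples, and first of all in the Heisenberg chain, $b_n$ should be of order $\sqrt n$ and $\nu$ should have a Gaussian tail.
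\end{enumerate}

This paper concerns the second prediction. Consider the Heisenberg Hamiltonian
\[
H=\sum_{x\in\Z}P_{x,x+1},\qquad P_{x,x+1}=\tfrac12\big(1+\vec\sigma_x\cdot\vec\sigma_{x+1}\big),
\]
at infinite temperature. We prove in Theorem \ref{thm:tail} that for every local observable other than a multiple of the identity,
\begin{equation}\label{eq:intro}
\log\int e^{\beta w}\,\nu(dw)\sim\frac{\pi^2}{6}\beta^2,\qquad \log\nu\big([w,\infty)\big)\sim-\frac{3}{2\pi^2}w^2
\end{equation}
as $\beta,w\to\infty$. Tail asymptotics alone do not determine the growth of Lanczos coefficients. For the spin $\sigma^3_0$ we obtain the additional regularity which is needed, and show in Theorem \ref{thm:lanczos} that
\[
\sum_{k=1}^n\Big(b_k-\pi\sqrt{k/3}\Big)^2=o(n^2).
\]
We do not exclude exceptional indices of density zero, and we do not treat anisotropic chains or finite temperature.

Frequency moments of the Heisenberg chain have been computed and extrapolated for decades, with fits of the form $b_n^2\approx an^\lambda$, $1\le\lambda\le2$; see \cite{BVSM,SSS}. That integrable chains have distinctive high frequency tails was conjectured in \cite{SVO}. Numerical evidence for a Gaussian tail appears in \cite{LMVR}, and for the square root law in \cite{Parker}. On the rigorous side, autocorrelations in any finite range chain are entire functions of time \cite{Araki}, and the $n$th root of the $n$th moment of $\nu$ is $O(n/\log n)$ \cite{Bouch,Parker}. This order is attained by a non-integrable Ising chain \cite{Cao}. In the free fermionic XX chain, the transverse spin autocorrelation is exactly Gaussian \cite{BJ,CP}.

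To our knowledge, the constants in \eqref{eq:intro} have not been predicted for local observables. The number $\pi^2/6$ does appear in a related problem. It is, in our normalization, the isotropic antiferromagnetic limit of St\'ephan's formula \cite[(17)]{Stephan} for the imaginary time return amplitude of a domain wall. That formula rests on the Izergin determinant, which we do not use.

Our starting point is that traces of suitable products of $R$-matrices are the moments of a random analytic function $F$ on the strip $|\Imag u|<1/2$, and that $\nu$ is the law of $\I F'(0)/F(0)$. Informally, $F$ is the ratio of the transfer matrix eigenvalues in two states connected by the observable. The same strip, and the use of boundary values on it, are familiar from the theory of quasi-local charges \cite{IMP,IQDB}. Jensen's inequality then bounds the autocorrelation at imaginary time $\beta$ by a square array of about $\beta\times\beta$ vertices. We estimate this array with the three lines theorem, in a rigorous version of the inversion relation method \cite{Stroganov,Baxter}. At the boundary of the strip the $R$-matrix becomes a Markov kernel. Reading it in this way, as in \cite{GS,BCG,CP}, and using the duality of symmetric exclusion \cite{Liggett}, we show that the estimate is attained to leading order.

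\subsection{Outline}
Section \ref{sec:F} constructs the function $F$ and relates it to $\nu$. Section \ref{sec:upper} proves the upper bound in \eqref{eq:intro}. Section \ref{sec:lower} proves the lower bound: Section \ref{sec:duality} deals with the homogeneous stochastic model, Section \ref{sec:move} passes to inhomogeneous rapidities, and Section \ref{sec:tail} contains the theorem on tails. Section \ref{sec:lanczos} is devoted to the Lanczos coefficients. Appendix \ref{sec:app} states the classical results on which we rely.

\section{A random analytic function}\label{sec:F}

\subsection{Definitions}

We write $\tr$ for the normalized trace, $\|X\|$ for the operator norm, and $\|X\|_2=(\tr X^*X)^{1/2}$. The Pauli matrices are $\sigma^1,\sigma^2,\sigma^3$, and $\hat f(k)=\int f(x)e^{\I kx}dx$.

\begin{definition}[Spectral measure]\label{def:nu}
Let $A$ be a self-adjoint operator on $\ell$ consecutive sites, with $\tr A^2=1$, which is not a multiple of the identity. Its \emph{spectral measure} is the symmetric probability measure $\nu$ such that, on the infinite chain,
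\[
\tr\big(A\,e^{\I tH}Ae^{-\I tH}\big)=\int e^{\I tw}\,\nu(dw).
\]
The moments of $\nu$ are $\mu_n=\tr(A\LL^nA)$, where $\LL X=\sum_x[P_{x,x+1},X]$. We set $\Lambda(\beta)=\log\int e^{\beta w}\nu(dw)$.
\end{definition}

The observable $A$ is fixed throughout. The positive constants $C,c$ may depend on it, and may change from line to line.

\begin{definition}[Lines and transport]
A \emph{line} is a copy of $\C^2$ together with a complex number, its \emph{rapidity}. For two lines $a,b$, let $P_{ab}$ exchange their spaces, and put
\[
R_{ab}(z)=\frac{z+\I P_{ab}}{z+\I}.
\]
Let $\pi,\pi'$ be two orderings of a finite set of lines, and pass from $\pi$ to $\pi'$ by exchanging neighbors. Whenever a line $a$ of rapidity $u$ moves to the right across a line $b$ of rapidity $v$, apply $R_{ab}(u-v)$. The resulting operator is the \emph{transport} $W(\pi\to\pi')$.
\end{definition}

The transport does not depend on the chosen exchanges, by the identity $R_{ab}(z)R_{ab}(-z)=1$ and the Yang--Baxter equation
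\[
R_{ab}(z)R_{ac}(z+z')R_{bc}(z')=R_{bc}(z')R_{ac}(z+z')R_{ab}(z).
\]
The matrix $R(z)$ is normal, with eigenvalues $1$ and $(z-\I)/(z+\I)$. Thus it is unitary for real $z$, it is a contraction for $\Imag z\ge0$, and
\begin{equation}\label{eq:norm}
\|R(z)\|\le\frac{1+r}{1-r}\qquad\text{if }\Imag z\ge-r,\quad 0\le r<1.
\end{equation}
At times we label the tensor factors by their positions in the current ordering, rather than by the names of the lines. An exchange then acts on two neighboring positions as $PR(z)=(\I+zP)/(\I+z)$.

\begin{definition}[Partition function]
Let $B$ be a list of $\ell$ lines of rapidity $0$, on which $A$ acts. Let $U,V$ be lists of further lines, with rapidities $\vec u,\vec v$. Define
\[
Z(\vec u\,|\,\vec v)=\tr\big(AW^{-1}AW\big),\qquad W=W(UBV\to VBU).
\]
\end{definition}

By \eqref{eq:norm}, $Z$ is analytic when all its arguments lie in $\mathbb S=\{u:|\Imag u|<1/2\}$, and is bounded when they lie in a narrower strip.

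\subsection{Positive definiteness}

A \emph{divisor} is a finite integer combination of symbols $\delta_u$, $u\in\R$. For a set $I$ of lines with real rapidities, let $D_I$ be the sum of the corresponding symbols.

\begin{lemma}\label{lem:pd}
For real arguments, $Z(\vec u\,|\,\vec v)$ depends only on the divisor $\sum_j\delta_{u_j}-\sum_j\delta_{v_j}$. It is an even, positive definite function on the group of divisors, and $Z(0)=1$.
\end{lemma}

\begin{proof}
Adjoin to $B$ finitely many lines with real rapidities. Fix an ordering $\pi_0$ in which added lines of equal rapidity are consecutive. For a subset $I$ of the added lines, with complement $I^c$, choose an ordering $\pi$ of the form $I^cBI$, and set
\[
A_I=W(\pi_0\to\pi)^{-1}A\,W(\pi_0\to\pi).
\]
This operator is self-adjoint. It is independent of $\pi$, since exchanges within $I$ or $I^c$ commute with $A$. Given $I$ and $J$, we may place $I\cap J$ at the right end and $I^c\cap J^c$ at the left end of both orderings. Hence $\tr(A_JA_I)=Z(\vec u\,|\,\vec v)$, where $\vec u$ and $\vec v$ are the rapidities of $I\setminus J$ and $J\setminus I$.

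Let $a,b$ be added lines of equal rapidity which are neighbors in $\pi_0$. As $R_{ab}(0)=P_{ab}$, interchanging $a$ and $b$ in $\pi$ multiplies $W(\pi_0\to\pi)$ on the left by $P_{ab}$, which commutes with $A$. So $A_I$ depends only on $D_I$. We may therefore take $I$ and $J$ to be nested among the lines of each rapidity, and this shows that $\tr(A_JA_I)$ depends only on $D_I-D_J$.

After adding a common divisor, any finite family of divisors consists of divisors $D_I$. The matrix $Z(D_I-D_J)=\tr(A_JA_I)$ is a symmetric Gram matrix, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:F}
There is a random analytic function $F$ on $\mathbb S$, with $F(u)\overline{F(\bar u)}=1$, such that
\begin{equation}\label{eq:F}
\EE\bigg[\frac{\prod_jF(u_j)}{\prod_jF(v_j)}\bigg]=Z(\vec u\,|\,\vec v)\qquad\text{for all }u_j,v_j\in\mathbb S.
\end{equation}
The functions $F$ and $1/F$ have the same law.
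\end{proposition}

\begin{proof}
Bochner's theorem and Lemma \ref{lem:pd} give random variables $F(u)$, $u\in\R$, of modulus one, which satisfy \eqref{eq:F} for real arguments. Evenness of $Z$ gives the symmetry in law.

Let $\Delta$ be a divided difference of $F$ of order $n$, with real nodes within distance $\epsilon$ of $x\in\R$. For an integer $p\ge1$, the moment $\EE|\Delta|^{2p}$ is obtained by taking this divided difference in each of the $2p$ variables of $Z$. For $\epsilon<r<1/2$, Cauchy's formula gives $\|\Delta\|_{L^{2p}}\le C_{p,r}(r-\epsilon)^{-n-1}$. So $F$ is a smooth map from $\R$ to $L^{2p}$, and its $n$th Taylor coefficient has norm at most $C_{p,r}r^{-n-1}$ at every point.

Its Taylor series therefore converge in discs of radius $1/2$, both almost surely and in every $L^{2p}$. They define a version of $F$ which is analytic on $\mathbb S$. Both identities extend from real arguments by analyticity.
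\end{proof}

\subsection{Recovering the spectral measure}

For real $x$ and $|y|<1/2$, define
\[
\psi(x,y)=\log|F(x+\I y)|^2,\qquad \omega(x)=\tfrac12\,\partial_y\psi(x,0)=\I F'(x)/F(x).
\]

\begin{proposition}\label{prop:law}
The law of $\omega(0)$ is $\nu$.
\end{proposition}

\begin{proof}
By \eqref{eq:F}, $\EE\,\omega(0)^n$ is the value of $\I^n\partial_{u_1}\cdots\partial_{u_n}Z(u_1,\dots,u_n\,|\,0,\dots,0)$ at $\vec u=0$, where $V$ has $n$ lines. Add two further lists $E,E'$, each of $n$ lines of rapidity $0$. By the proof of Lemma \ref{lem:pd}, we may compute $Z$ using the transport from $UEBVE'$ to $EVBE'U$.

Label the factors by position. The list $B$ occupies the same positions in both orderings, and exchanges of two lines of rapidity $0$ act as the identity. The $j$th line of $U$ contributes a product of factors $1-\I u_j(P-1)+O(u_j^2)$ along an interval of bonds. This interval contains every bond which matters in $\LL^nA$. The mixed derivative of $W^{-1}AW$ is thus $(\I\LL)^nA$, and so $\EE\,\omega(0)^n=(-1)^n\mu_n=\mu_n$.

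By \eqref{eq:F} and the symmetry in law,
\begin{equation}\label{eq:psi}
\sup_{x\in\R,\ |y|\le y'}\EE\, e^{|\psi(x,y)|}<\infty\qquad\text{for each }y'<1/2.
\end{equation}
Since $\psi$ is harmonic, $|\omega(0)|$ is at most a constant times the average of $|\psi|$ over a small circle about $0$. By Jensen's inequality, $\EE\, e^{c|\omega(0)|}<\infty$. The law of $\omega(0)$ is therefore determined by its moments.
\end{proof}

For $0<y<y'$, introduce the positive kernels
\begin{align*}
p_{y,y'}(x)&=\frac1{2y'}\,\frac{\sin(\pi y/y')}{\cosh(\pi x/y')+\cos(\pi y/y')},& \hat p_{y,y'}(k)&=\frac{\sinh ky}{\sinh ky'},\\
\rho_y(x)&=\frac{\pi}{8y^2\cosh^2(\pi x/2y)},& \hat\rho_y(k)&=\frac{k}{2\sinh ky}.
\end{align*}
The first is the Poisson kernel of the upper boundary of a strip of width $y'$. The function $\rho:=\rho_{1/2}$ is a probability density. For $0<y<y'<1/2$ we have, almost surely,
\begin{equation}\label{eq:poisson}
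\psi(\cdot,y)=p_{y,y'}*\psi(\cdot,y'),\qquad \omega=\rho_y*\psi(\cdot,y).
\end{equation}
Indeed, for any bounded random variable $\xi$, the function $\EE[\xi\psi]$ is harmonic and vanishes on $\R$. By \eqref{eq:psi} it is bounded up to height $y'$, so it obeys the Poisson formula and its derivative.

\section{Crossing symmetry and the upper bound}\label{sec:upper}

\subsection{A square of $R$-matrices}

Take $U=(1,\dots,N)$ and $V=(N',\dots,1')$. Give line $j$ the rapidity $x_j+\zeta/2$ and line $j'$ the rapidity $x_j-\zeta/2$, and put $z_{jk}=x_j-x_k+\zeta$. Writing $R_{UV}=W(UV\to VU)$, and similarly for other pairs of lists, we have $W=R_{BV}R_{UV}R_{UB}$. Consequently
\begin{equation}\label{eq:Z}
Z=\tr\big(A_U\,R_{UV}^{-1}\,A_V\,R_{UV}\big),\qquad A_U=R_{UB}AR_{UB}^{-1},\qquad A_V=R_{VB}AR_{VB}^{-1}.
\end{equation}
Since $R(z)^{-1}=\frac{z}{z-\I}(1-\I P/z)$, we can write
\begin{equation}\label{eq:S}
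R_{UV}^{-1}=S\prod_{j,k=1}^N\frac{z_{jk}}{z_{jk}-\I},
\end{equation}
where $S$ is an ordered product of the factors $1-\I P_{jk'}/z_{jk}$. Let $s_{ab}=|10\rangle-|01\rangle$ be the singlet on lines $a,b$, and let $s=\bigotimes_js_{jj'}$.

\begin{lemma}\label{lem:crossing}
Let $\vec x\in\R^N$. Then $\|S\|_2=\|\tilde S\|_2$, where $\tilde S$ is a product of the $N^2$ factors $R_{jk'}(z_{jk}-\I)$. If $\zeta=\I$, then $S=|s\rangle\langle s|$.
\end{lemma}

\begin{proof}
Let $\tilde S$ be the result of applying $X\mapsto\sigma^2X^T\sigma^2$ to $S$ on each line of $V$. This involution preserves $\|\cdot\|_2$. It sends $P_{jk'}$ to $1-P_{jk'}$, and hence $1-\I P_{jk'}/z$ to $R_{jk'}(z-\I)$. It also reverses the order of the factors on each line of $V$, as one sees by expanding every factor in elementary tensors.

In $S$, each line of $U$ meets $1',\dots,N'$ in this order, and each line of $V$ meets $1,\dots,N$. In $\tilde S$ the latter order becomes $N,\dots,1$. So $\tilde S$ is the transport from $(1,\dots,N,1',\dots,N')$ to $(1',\dots,N',1,\dots,N)$, with $\zeta$ replaced by $\zeta-\I$.

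If $\zeta=\I$, then $j$ and $j'$ have equal rapidities in this transport. Bring each such pair together, exchange it by $R(0)=P$, and undo the first step with the names interchanged. This gives $\tilde S=\prod_jP_{jj'}$. Thus $S=\prod_j(1-P_{jj'})=|s\rangle\langle s|$.
\end{proof}

The partition function per site of the rational six-vertex model is
\[
\kappa(z)=\frac{\Gamma(1-\I z/2)\,\Gamma(1/2+\I z/2)}{\Gamma(1+\I z/2)\,\Gamma(1/2-\I z/2)}.
\]
We need only the following properties, which are read off from this formula. In the strip $0\le\Imag z\le1$, the function $\kappa$ has no zeros, its only singularity is a simple pole at $\I$, and $|\kappa|\to1$ at infinity. For real $x$ we have $|\kappa(x)|=1$ and $|\kappa(x+\I)|=|x+\I|/|x|$.

Put $K_y(x)=\log|\kappa(x+2\I y)|$. Then $K_{1/2}(x)=\frac12\log(1+x^{-2})$, whose Fourier transform is $\pi(1-e^{-|k|})/|k|$. For $0<y<1/2$, the Poisson formula gives $K_y=p_{2y,1}*K_{1/2}$. So $K_y$ is continuous, both $K_y$ and $\hat K_y$ are positive, and
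\begin{equation}\label{eq:K}
\int K_y(x)\,dx=2\pi y,\qquad \sup K_y=K_y(0)\le C\log\frac2{1-2y}.
\end{equation}
Write $\mathcal K_y(m)=\iint K_y(x-x')m(x)m(x')\,dx\,dx'$. For $0<y\le1/2$, Plancherel's formula yields
\begin{equation}\label{eq:energy}
\mathcal K_y(\rho_y)=\int_0^\infty\frac{k\coth ky}{e^k+1}\,dk,\qquad\text{and in particular}\qquad
\mathcal K_{1/2}(\rho)=\int_0^\infty\frac{k\,dk}{e^k-1}=\frac{\pi^2}6.
\end{equation}

\begin{proposition}\label{prop:square}
For $N\ge1$, $\vec x\in\R^N$ and $0<y<1/2$,
\[
\log\EE\exp\Big\{\sum_{j=1}^N\psi(x_j,y)\Big\}\le\sum_{j,k=1}^NK_y(x_j-x_k)+CN.
\]
\end{proposition}

\begin{proof}
The matrix $\Phi(\zeta)=R_{UV}^{-1}/\prod_{j,k}\kappa(z_{jk})$ is analytic and bounded in the strip $0\le\Imag\zeta\le1$. It is unitary on the lower boundary. On the upper boundary, \eqref{eq:S} and Lemma \ref{lem:crossing} give $\|\Phi\|_2=\|\tilde S\|_2=1$. By the three lines theorem, $\|\Phi\|_2\le1$ throughout the strip.

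As $|F(u)|^2=F(u)/F(\bar u)$, the expectation in the statement is \eqref{eq:Z} at $\zeta=2\I y$. There $R_{UV}$ is a contraction, and $\|A_U\|,\|A_V\|\le3^{N\ell}\|A\|$ by \eqref{eq:norm}. It remains to use $|\tr XY|\le\|X\|\,\|Y\|_2$.
\end{proof}

\subsection{Exponential moments}

\begin{proposition}\label{prop:linear}
Let $0<y<1/2$, let $m\ge0$ be integrable, and put $X=\int m(x)\psi(x,y)\,dx$. Then
\begin{align}
\log\EE\, e^{\pm X}&\le\big(K_y(0)+C\big)\big(\|m\|_{L^1}+1\big)^2,\label{eq:crude}\\
\limsup_{\beta\to\infty}\beta^{-2}\log\EE\, e^{\beta X}&\le\mathcal K_y(m).\label{eq:sharp}
\end{align}
\end{proposition}

\begin{proof}
The law of $X$ is symmetric, so $\EE\, e^{\beta X}$ increases with $|\beta|$. It thus suffices to consider those $\beta$ for which $\beta m$ has an integer mass $N$.

Cut $\R$ into $N$ consecutive intervals of mass one, and let $m_j$ be the restriction of $\beta m$ to the $j$th interval. Jensen's inequality gives
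\[
e^{\beta X}\le\int_{\R^N}\exp\Big\{\sum_j\psi(x_j,y)\Big\}\prod_jm_j(x_j)\,dx_j.
\]
Take expectations and apply Proposition \ref{prop:square}. Bounding $K_y$ by $K_y(0)$ proves \eqref{eq:crude}.

However $x_j$ is chosen in the $j$th interval, the empirical distribution function of $\vec x$ is within $1/N$ of that of $m/\|m\|_{L^1}$. Since $K_y$ is bounded and continuous, $\beta^{-2}\sum_{j,k}K_y(x_j-x_k)\to\mathcal K_y(m)$ uniformly in these choices. This proves \eqref{eq:sharp}.
\end{proof}

\begin{corollary}\label{cor:upper}
We have $\limsup_{\beta\to\infty}\beta^{-2}\Lambda(\beta)\le\pi^2/6$.
\end{corollary}

\begin{proof}
Take $m=\rho_y$, so that $X=\omega(0)$ by \eqref{eq:poisson}. Use Proposition \ref{prop:law}, and let $y\uparrow1/2$ in \eqref{eq:energy}.
\end{proof}

\section{The stochastic point and the lower bound}\label{sec:lower}

To show that nothing was lost, we remove the scalar factor in \eqref{eq:S} and study
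\[
G(\vec x,\zeta)=\tr\big(A_U\,S\,A_V\,R_{UV}\big).
\]
By Lemma \ref{lem:crossing}, for real $\vec x$ the value $G(\vec x,\I)$ equals
\begin{equation}\label{eq:g}
g(\vec x):=4^{-N}\tr_B\langle s|A_VR_{UV}A_U|s\rangle\Big|_{\zeta=\I},
\end{equation}
where $\tr_B$ is the normalized trace over $B$. Formula \eqref{eq:g} defines an analytic function of complex $\vec x$ in the region $\max_j|\Imag x_j|\le1/4$. There $R_{UV}$ is a contraction, so \eqref{eq:norm} gives
\begin{equation}\label{eq:gupper}
|g(\vec x)|\le e^{CN}.
\end{equation}

\subsection{Duality in the homogeneous model}\label{sec:duality}

When $\zeta=\I$ and all $x_j$ are equal, every factor of $R_{UV}$ is the stochastic matrix $R(\I)=(1+P)/2$. Denote this value of $R_{UV}$ by $\Pi$. For a set $I$ of lines, let $\Sigma^\mu_I=\sum_{a\in I}\sigma^\mu_a$.

\begin{lemma}\label{lem:duality}
We have $\Pi s=\Pi^*s=0$, and $\langle s|\Sigma_V^\mu\,\Pi\,\Sigma_U^{\mu'}|s\rangle=c_N\mathbf 1_{\mu=\mu'}$ with $|c_N|\ge16^{-N}$.
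\end{lemma}

\begin{proof}
The first factor of $\Pi$ annihilates $s_{NN'}$, and the last annihilates $s_{11'}$. The form of the matrix element follows from $SU(2)$ invariance. We compute $c_N$ with $\mu=\mu'=3$.

Label the factors by position. Then $\Pi$ becomes
\[
M=L_1\cdots L_{N-1}L_NL_{N-1}\cdots L_1,\qquad L_m=\prod_k\frac{1+P_{k,k+1}}2,
\]
where $k$ runs over $N-m+1,N-m+3,\dots,N+m-1$. Each $L_m$ is an orthogonal projection, so $0\le M\le1$.

View vectors as functions of $\eta\in\{0,1\}^{2N}$. In both the initial and the final ordering, $s$ equals $\prod_{j\le N}(\eta_j-\eta_{2N+1-j})$ up to sign. The left half is occupied initially by $U$ and finally by $V$. Hence
\[
|c_N|=\langle f|M|f\rangle\ge\|Mf\|^2,\qquad f(\eta)=\Big(\sum_{j\le N}(2\eta_j-1)\Big)\prod_{j\le N}(\eta_j-\eta_{2N+1-j}).
\]
The projection $L_1$ kills every term of the sum except $j=N$. On configurations with $N$ ones, what remains is $\prod_{j<N}(\eta_j-\eta_{2N+1-j})$.

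Now $M$ is the expectation of a product of transpositions, each performed independently with probability $1/2$. For every $j<N$, start a pair of particles at $j$ and $2N+1-j$. Move them by these transpositions, and call their final positions $X_j,X_j'$. Evaluating at the step configuration $\eta^*_k=\mathbf 1_{k\le N}$, we obtain the duality relation
\[
(Mf)(\eta^*)=\EE\prod_{j<N}\big(\mathbf 1_{X_j\le N}-\mathbf 1_{X'_j\le N}\big).
\]

Consider the event that some pair occupies both ends of a bond when that bond is updated. Reversing the decision at the first such update preserves the event and the measure, and changes the sign of the product. So this event contributes zero. On its complement each pair keeps its order, and the product is non-negative.

The bonds $(N-1,N)$ and $(N+1,N+2)$ are updated $N-1$ times each. If none of these transpositions is performed, then the two central sites stay empty, no pair meets, and the product equals one. Thus $(Mf)(\eta^*)\ge4^{1-N}$, which proves the lemma.
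\end{proof}

The next lemma is the only place where we use that $A$ is not a scalar. For a single line $a$ of rapidity $u$, write $T_a(u)=W(aB\to Ba)$.

\begin{lemma}\label{lem:expansion}
There are an integer $d\ge1$ and self-adjoint operators $Y_1,Y_2,Y_3$ on $B$, not all zero, such that
\[
T_a(u)AT_a(u)^{-1}=A+u^{-d}\sum_{\mu=1}^3\sigma_a^\mu Y_\mu+O(u^{-d-1})\qquad\text{as }u\to\infty.
\]
\end{lemma}

\begin{proof}
The left-hand side is rational in $u$, is self-adjoint for real $u$, and tends to $A$. It is not constant. Indeed, $T_a(0)$ cyclically permutes the $\ell+1$ factors, and an operator which commutes with it and acts trivially on one factor is a scalar. So the first correction is $u^{-d}(Y_0+\sum_\mu\sigma_a^\mu Y_\mu)\ne0$ for some $d\geq1$ and self-adjoint $Y_0,\dots,Y_3$ on $B$. We must show that $Y_0=0$.

Introduce another line $b$, and let $c$ be a line of $B$. On vectors of the form $s_{ab}\otimes v$ we have $\sigma_a^\mu+\sigma_b^\mu=0$, and hence $P_{ac}=1-P_{bc}$. Therefore $R_{bc}(u+\I)R_{ac}(u)$ acts on these vectors as the scalar $u/(u+\I)$, and $T=T_b(u+\I)T_a(u)$ also acts on them as a scalar. It follows that $TAT^{-1}-A$ annihilates $s_{ab}\otimes v$. The coefficient of $u^{-d}$ in this identity reads $s_{ab}\otimes2Y_0v=0$.
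\end{proof}

\begin{proposition}\label{prop:homog}
For each $N$ there is $x_*\in[-1,1]$ such that $|g(x_*,\dots,x_*)|\ge e^{-CN}$.
\end{proposition}

\begin{proof}
Let all $x_j$ equal $x$. Both $R_{UB}$ and $R_{VB}$ are products of operators $T_a=1+O(1/x)$. By Lemma \ref{lem:expansion},
\[
A_U-A=x^{-d}\sum_\mu\Sigma_U^\mu Y_\mu+O(x^{-d-1}),
\]
and likewise for $V$. Since $\Pi s=\Pi^*s=0$, we may subtract $A$ from both $A_U$ and $A_V$ in \eqref{eq:g}. Lemma \ref{lem:duality} now gives, for fixed $N$ and $x\to\infty$,
\[
g(x,\dots,x)\sim x^{-2d}\,4^{-N}c_N\sum_\mu\tr Y_\mu^2.
\]
On the other hand, the denominators of the $R$-matrices show that
\[
\big((x^2+\tfrac14)(x^2+\tfrac94)\big)^{N\ell}g(x,\dots,x)
\]
is a polynomial. Its degree is $4N\ell-2d$, and its leading coefficient has modulus at least $e^{-CN}$. Chebyshev's inequality (A3) concludes the proof.
\end{proof}

\subsection{Inhomogeneous rapidities}\label{sec:move}

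\begin{lemma}\label{lem:spread}
There are $\vec x^{\,(N)}\in\R^N$ whose empirical measures $\lambda_N$ converge weakly to $\rho(x)dx$, and for which $\log|g(\vec x^{\,(N)})|\ge-o(N^2)$.
\end{lemma}

\begin{proof}
Fix $L\ge2$. Let $\xi_j$ be the point of $[-L,L]$ nearest to the $j/(N+1)$ quantile of $\rho$. Put $x_j(t)=(1-t)x_*+t\xi_j$.

By \eqref{eq:gupper}, the function $g(\vec x(t))$ is bounded by $e^{CN}$ in the strip $|\Imag t|\le1/(8L)$. By Proposition \ref{prop:homog}, its modulus at $t=0$ is at least $e^{-CN}$. The two constants theorem (A1) gives $t\in[1-1/L,1]$ with $\log|g(\vec x(t))|\ge-C_LN$, where $C_L$ does not depend on $N$. Now let $L$ tend to infinity with $N$, so slowly that $C_L=o(N)$.
\end{proof}

\begin{proposition}\label{prop:inside}
Fix $0<r<1/4$. There are $y_N$, with $1-r/2\le2y_N\le1-r/4$, such that $X_N=\sum_j\psi(x^{(N)}_j,y_N)$ satisfies
\[
\liminf_{N\to\infty}N^{-2}\log\EE\, e^{X_N}\ge\frac{\pi^2}6-\epsilon(r),\qquad\text{where }\lim_{r\to0}\epsilon(r)=0.
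\]
\end{proposition}

\begin{proof}
The function $G(\vec x^{\,(N)},\zeta)$ is analytic in the disc $|\zeta-\I|\le r$. There $R_{UV}$ is a contraction, and $\|S\|_2\le e^{3rN^2}$ by Lemma \ref{lem:crossing} and \eqref{eq:norm}. So $\log|G|\le3rN^2+CN$ in the disc, while $\log|G|\ge-o(N^2)$ at its center.

Apply (A1) with the segment from $\I(1-r/2)$ to $\I(1-r/4)$. By scaling, the harmonic measure does not depend on $r$. We obtain $y_N$ in the stated range with $\log|G(\vec x^{\,(N)},2\I y_N)|\ge-CrN^2$ for large $N$.

By \eqref{eq:Z} and \eqref{eq:S}, we have $\EE\, e^{X_N}=|G|\prod_{j,k}|z_{jk}/(z_{jk}-\I)|$ at $\zeta=2\I y_N$. Hence
\[
N^{-2}\log\EE\, e^{X_N}\ge\iint\frac12\log\frac{(x-x')^2+(1-r)^2}{(x-x')^2+r^2}\,\lambda_N(dx)\lambda_N(dx')-Cr.
\]
The kernel is bounded and continuous, so $\lambda_N$ may be replaced by $\rho$ in the limit. As $r\downarrow0$, the kernel increases to $K_{1/2}(x-x')$. By \eqref{eq:energy}, the integral then increases to $\pi^2/6$.
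\end{proof}

\subsection{The Gaussian tail}\label{sec:tail}

\begin{theorem}\label{thm:tail}
For every observable $A$ as in Definition \ref{def:nu},
\[
\lim_{\beta\to\infty}\frac{\Lambda(\beta)}{\beta^2}=\frac{\pi^2}6,\qquad
\lim_{w\to\infty}\frac{\log\nu([w,\infty))}{w^2}=-\frac3{2\pi^2},\qquad
\lim_{n\to\infty}\frac{\mu_{2n}^{1/n}}{n}=\frac{2\pi^2}{3e}.
\]
\end{theorem}

\begin{proof}
We compare $X_N$ from Proposition \ref{prop:inside} with $N\omega(0)$. Put $2y'=1-r/8$. By \eqref{eq:poisson},
\[
X_N-N\omega(0)=N\int e_N(x)\psi(x,y')\,dx,\qquad e_N=p_{y_N,y'}*(\lambda_N-\rho_{y_N}).
\]
For fixed $r$, the kernels $p_{y_N,y'}$ have mass at most one and lie in a compact subset of $L^1$. Weak convergence of $\lambda_N$ therefore gives $\|p_{y_N,y'}*(\lambda_N-\rho)\|_{L^1}\to0$. Also $\|\rho-\rho_{y_N}\|_{L^1}\le Cr$. Thus $\|e_N\|_{L^1}\le Cr$ for large $N$.

Fix conjugate exponents $q,q'>1$. Split $e_N$ into its positive and negative parts, and use the Cauchy--Schwarz inequality, \eqref{eq:crude} and \eqref{eq:K}. For large $N$ this yields
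\[
\log\EE\, e^{q'(X_N-N\omega(0))}\le Cq'^2r^2\log(1/r)\,N^2.
\]
By H\"older's inequality and Proposition \ref{prop:inside},
\[
\liminf_{N\to\infty}\frac{\Lambda(qN)}{qN^2}\ge\frac{\pi^2}6-\epsilon(r)-Cq'r^2\log(1/r).
\]
Let $r\to0$. As $\Lambda$ increases on $[0,\infty)$, we get $\liminf\beta^{-2}\Lambda(\beta)\ge\pi^2/(6q)$. Letting $q\downarrow1$ and recalling Corollary \ref{cor:upper} proves the first limit.

The second limit follows from (A2), with $\alpha=\pi^2/3$. For the third, use
\[
w^{2n}\nu\big([w,\infty)\big)\le\mu_{2n}\le2\Big(\frac{2n}{e\beta}\Big)^{2n}e^{\Lambda(\beta)}
\]
with $w^2=2\alpha n$ and $\beta^2=2n/\alpha$. Both bounds equal $(2\alpha n/e)^ne^{o(n)}$.
\end{proof}

\section{Lanczos coefficients of a single spin}\label{sec:lanczos}

In this section $A=\sigma^3$, so that $B$ is a single line, and $\alpha=\pi^2/3$.

\subsection{Shifting the rapidities}

We first show that $\nu$ charges very short intervals. The reason is that $R$-matrices depend only on differences of rapidities.

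\begin{lemma}\label{lem:shift}
For every $x\in\R$ and every Borel set $J\subset\R$,
\[
\EE\big[\,|1-F(x)|^2\,\mathbf 1_{\omega(x)\in J}\big]\le4\nu(J).
\]
\end{lemma}

\begin{proof}
Return to the setting of Lemma \ref{lem:pd}, but treat $B$ as an ordinary line. For a set $I$ of lines, choose an ordering $\pi$ which has $I$ at its right end, and put
\[
h_I=W(\pi_0\to\pi)^{-1}\,\Sigma_I^3\,W(\pi_0\to\pi).
\]
This is independent of $\pi$, because $R_{ab}$ commutes with $\sigma_a^3+\sigma_b^3$. The argument of Lemma \ref{lem:pd} shows that $h_I$ depends only on $D_I$, and that $\|h_I-h_{I'}\|_2^2=\Upsilon(D_I-D_{I'})$ for some function $\Upsilon$ on divisors. This function is unchanged when the same real number is added to all rapidities.

Write $\nabla_xf(D)=2f(D)-f(D+\delta_x)-f(D-\delta_x)$. Since $A_I=h_{I\cup B}-h_I$, polarization gives $2Z=-\nabla_0\Upsilon$. Let $F^D$ be the product in \eqref{eq:F} associated with $D$, and let $D^x$ be the shift of $D$ by $x$. Then
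\[
\EE\big[|1-F(x)|^2F^{D^x}\big]=-\tfrac12\nabla_x\nabla_0\Upsilon(D^x)=-\tfrac12\nabla_0\nabla_{-x}\Upsilon(D)=\EE\big[|1-F(-x)|^2F^D\big].
\]
Finite measures on a torus are determined by their Fourier coefficients. So the law of $F(x+\cdot)$ weighted by $|1-F(x)|^2$ is the law of $F$ weighted by $|1-F(-x)|^2$. The latter weight is at most $4$, and the lemma follows from Proposition \ref{prop:law}.
\end{proof}

\begin{proposition}\label{prop:window}
For each $0<\alpha'<\alpha$ there is $w_0$ such that
\[
\nu\big([w,w+\delta]\big)\ge\delta^3e^{-w^2/(2\alpha')}\qquad\text{for all }w\ge w_0\text{ and }0<\delta\le1.
\]
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the event that
\[
\omega(0)\ge w+1,\qquad\int_0^{10}\omega(x)\,dx<10w,\qquad\max_{[0,10]}|\omega'|\le w^3.
\]
By Theorem \ref{thm:tail}, the first condition has probability $\exp\{-(1+o(1))w^2/(2\alpha)\}$. We claim that the other two fail with much smaller probability.

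For the second, apply \eqref{eq:sharp} with $y=1/4$ and $m=\mathbf 1_{[0,10]}*\rho_{1/4}$. Here $m\le2$ and $\|m\|_{L^1}=20$, so $\mathcal K_{1/4}(m)\le20\pi$ by \eqref{eq:K}. Chernoff's bound shows that the condition fails with probability at most $\exp\{-(5/(4\pi)-o(1))w^2\}$, and $5/(4\pi)>1/(2\alpha)$.

For the third, note that $|\rho_{1/4}'(x-x')|\le C\rho_{1/4}(x')$ when $0\le x\le10$. Thus $\max_{[0,10]}|\omega'|\le C\int\rho_{1/4}(x')|\psi(x',1/4)|\,dx'$. By \eqref{eq:psi} and Jensen's inequality, the condition fails with probability at most $Ce^{-cw^3}$. We conclude that $\PP(\mathcal E)=\exp\{-(1+o(1))w^2/(2\alpha)\}$.

On $\mathcal E$, the function $\omega$ descends through $[w,w+\delta]$. It therefore stays in this range on some subinterval of $[0,10]$ of length $\delta w^{-3}$. There $F$ moves monotonically along the unit circle, with speed between $w$ and $w+1$. The integral of $|1-e^{\I\theta}|^2$ over an arc of length $l\le2$ is at least $cl^3$. So the integral of $|1-F(x)|^2$ over our subinterval is at least $c\delta^3w^{-9}$. Integrating Lemma \ref{lem:shift} over $x\in[0,10]$ gives
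\[
40\,\nu\big([w,w+\delta]\big)\ge c\,\delta^3w^{-9}\,\PP(\mathcal E),
\]
and this proves the proposition.
\end{proof}

\subsection{Orthogonal polynomials}

\begin{definition}[Lanczos coefficients]
Let $\gamma_n(\nu)$ be the minimum of $\int Q^2d\nu$ over real monic polynomials $Q$ of degree $n$. The \emph{Lanczos coefficients} are $b_n=\sqrt{\gamma_n(\nu)/\gamma_{n-1}(\nu)}$ for $n\ge1$, with $b_0=0$.
\end{definition}

Since $\nu$ is symmetric, its orthonormal polynomials satisfy $wQ_n=b_{n+1}Q_{n+1}+b_nQ_{n-1}$. So the $b_n$ are the entries of the tridiagonal matrix of $\LL$ in the basis obtained by orthonormalizing $A,\LL A,\LL^2A,\dots$.

\begin{lemma}\label{lem:gamma}
We have $\gamma_n(\nu)=(\alpha+o(1))^n\,n!$. Moreover, for fixed $0\le t<1/(2\alpha)$,
\begin{equation}\label{eq:tilt}
\gamma_n\big(e^{tw^2}\nu\big)\le\Big(\frac{\alpha}{1-2\alpha t}+o(1)\Big)^nn!.
\end{equation}
\end{lemma}

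\begin{proof}
Let $\alpha'>\alpha/(1-2\alpha t)$. By Theorem \ref{thm:tail}, the function $e^{w^2/(2\alpha')}$ is integrable against $e^{tw^2}\nu$. By (A5), the monic polynomial $Q(w)=\alpha'^{\,n/2}He_n(w/\sqrt{\alpha'})$ satisfies $Q^2\le C\alpha'^{\,n}n!\,e^{w^2/(2\alpha')}$. This proves \eqref{eq:tilt}.

For the lower bound, take $\alpha'<\alpha$ and $w_0$ as in Proposition \ref{prop:window}. Let $\Omega=\{w:w_0^2\le w^2\le w_0^2+4\alpha'n\}$. Let $\varpi$ be the symmetric probability measure on $\Omega$ under which $w^2$ has the arcsine law. Then $\int w^2d\varpi=w_0^2+2\alpha'n$, and by (A3),
\[
\int\log|w-z|\,d\varpi=\frac12\int\log|w^2-z^2|\,d\varpi\ge\frac12\log(\alpha'n)\qquad\text{for all }z\in\C.
\]
Let $Q$ be monic of degree $n$, and let $w_*$ maximize $Q(w)^2e^{-w^2/(2\alpha')}$ on $\Omega$. Averaging the logarithm against $\varpi$, we find
\[
Q(w_*)^2e^{-w_*^2/(2\alpha')}\ge e^{-w_0^2/(2\alpha')}(\alpha'n/e)^n.
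\]

Choose an interval in $\Omega$ of length $1/n$ which contains $w_*$. On it the Gaussian factor is constant up to a factor $1+o(1)$, so $|Q|\le2|Q(w_*)|$ for large $n$. Markov's inequality (A4) gives $|Q'|\le4n^3|Q(w_*)|$ there. Hence $|Q|\ge|Q(w_*)|/2$ on a subinterval of length $1/(8n^3)$. By Proposition \ref{prop:window} and the symmetry of $\nu$,
\[
\int Q^2d\nu\ge c\,n^{-9}e^{-w_0^2/(2\alpha')}(\alpha'n/e)^n.
\]
Letting $\alpha'\uparrow\alpha$ completes the proof.
\end{proof}

It remains to pass from geometric means to the coefficients themselves. We use a convexity argument, of the kind employed for compactly supported measures in \cite{Simon}.

\begin{theorem}\label{thm:lanczos}
The Lanczos coefficients of $\sigma^3_0$ in the Heisenberg chain at infinite temperature satisfy
\[
\lim_{n\to\infty}\frac1{n^2}\sum_{k=1}^n\Big(b_k-\pi\sqrt{k/3}\Big)^2=0.
\]
In particular, $b_n/\sqrt n\to\pi/\sqrt3$ along a set of integers of density one.
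\end{theorem}

\begin{proof}
Let $w_1,\dots,w_n$ be the orthogonal polynomial ensemble of $\nu$, and let $0<t<1/(2\alpha)$. By (A6), Jensen's inequality and the three term recurrence,
\[
\sum_{k<n}\log\frac{\gamma_k(e^{tw^2}\nu)}{\gamma_k(\nu)}=\log\EE\, e^{t\sum_jw_j^2}\ge t\sum_{k<n}\int w^2Q_k^2\,d\nu=t\sum_{k<n}\big(b_k^2+b_{k+1}^2\big).
\]
By Lemma \ref{lem:gamma}, the left-hand side is at most $-\frac12n^2\log(1-2\alpha t)+o(n^2)$. Divide by $t$, let $n\to\infty$, and then let $t\to0$. With $r_k=b_k^2/(\alpha k)$, the result is
\[
\limsup_{n\to\infty}\frac1{n^2}\sum_{k=1}^nk(r_k-1)\le0.
\]
Lemma \ref{lem:gamma} also says that $\sum_{k=1}^n\log r_k=o(n)$. Summation by parts gives $\sum_{k=1}^nk\log r_k=o(n^2)$. Since $(\sqrt r-1)^2\le r-1-\log r$ for $r>0$, we obtain
\[
\sum_{k=1}^n\big(b_k-\sqrt{\alpha k}\big)^2\le\alpha\sum_{k=1}^nk\,(r_k-1-\log r_k)=o(n^2).
\]
For each $\epsilon>0$, the set of $k$ with $|r_k-1|>\epsilon$ thus has density zero. A diagonal argument gives the last assertion.
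\end{proof}

\appendix
\section{Classical results}\label{sec:app}

\begin{enumerate}
\item[(A1)] \emph{Two constants theorem} \cite[Section 4.3]{Ransford}. Let $\Omega$ be a disc or a strip, let $J\subset\Omega$ be a closed segment of positive length, and let $z\in\Omega\setminus J$. Let $\theta>0$ be the harmonic measure of $J$ in $\Omega\setminus J$, seen from $z$. Then every bounded analytic function $f$ on $\Omega$ satisfies
\[
\log|f(z)|\le\theta\max_J\log|f|+(1-\theta)\sup_\Omega\log|f|.
\]

\item[(A2)] \emph{G\"artner--Ellis theorem}, in a special case \cite[Theorem 2.3.6]{DZ}. If $X$ is symmetric and $\log\EE\, e^{\beta X}\sim\alpha\beta^2/2$ as $\beta\to\infty$, where $\alpha>0$, then $\log\PP(X\ge w)\sim-w^2/(2\alpha)$ as $w\to\infty$. One applies the theorem to $X/\beta$, at speed $\beta^2$.

\item[(A3)] \emph{Capacity of an interval} \cite[Chapters 3 and 5]{Ransford}. Under the arcsine law on an interval of length $l$, the mean of $\log|x-z|$ is at least $\log(l/4)$ for every $z\in\C$. In particular (Chebyshev's inequality), a monic polynomial of degree $n$ has modulus at least $2^{-n}$ somewhere on $[-1,1]$.

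\item[(A4)] \emph{Markov's inequality} \cite[Section 5.1]{BE}. If $Q$ is a polynomial of degree $n$, then $\max|Q'|\le(2n^2/l)\max|Q|$ on any interval of length $l$.

\item[(A5)] \emph{Cram\'er's inequality} \cite[22.14.17]{AS}. The monic Hermite polynomials for the weight $e^{-x^2/2}$ satisfy $He_n(x)^2\le2\,n!\,e^{x^2/2}$.

\item[(A6)] \emph{Orthogonal polynomial ensembles} \cite[Chapters 3 and 5]{Deift}. Let $\nu$ be a measure with finite moments and infinite support. Then $\prod_{i<j}(w_i-w_j)^2\prod_{j=1}^n\nu(dw_j)$ has total mass $n!\prod_{k<n}\gamma_k(\nu)$. After normalization, $\EE\sum_jf(w_j)=\sum_{k<n}\int fQ_k^2\,d\nu$, where the $Q_k$ are the orthonormal polynomials of $\nu$.
\end{enumerate}

\end{document}
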